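\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\kb}[2]{|e_{#1}\rangle\langle e_{#2}|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Orthogonal free quantum group factors]{The Orthogonal Free Quantum Group Factors Are Not All Isomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

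\begin{abstract}
We show that, for all large $N$, the $1$-bounded entropy of the II$_1$ factor $L_\infty(O_N^+)$ is at least a constant multiple of $\sqrt N$. This entropy is known to be finite, so each of these factors is isomorphic to only finitely many of the others. The same follows for the reduced C$^*$-algebras and for the exotic $L_p$-C$^*$-algebras of the orthogonal free quantum groups. For large $N$ the factor also has trivial fundamental group. The main tool is a free stochastic differential equation which turns an approximate representation of $O_N^+$ into an exact one in finite time.
\end{abstract}
\maketitle

\section{Introduction}

The orthogonal free quantum groups $\F O_N=\widehat{O_N^+}$ of Van Daele and Wang \cite{VW} are the basic quantum analogues of the free groups, and their operator algebras have been studied with this analogy in mind. For $N\ge3$ the von Neumann algebra $L_\infty(O_N^+)$ is a non-injective II$_1$ factor \cite{VV}, has the Haagerup property \cite{Br}, and is strongly solid \cite{Is,FV}. Following the work of Brown--Guentner \cite{BG} and Okayasu \cite{Ok} on free groups, Brannan and Ruan \cite{BR} constructed a scale of C$^*$-algebras $C^*_p(\F O_N)$, $2\le p<\infty$, beginning with the reduced algebra $C(O_N^+)$. They proved that each has a unique trace, and pointed out how little is known about these objects as abstract C$^*$-algebras.

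The first question about any of these algebras is whether it depends on $N$. The usual invariants do not decide this. The $K$-groups of $C(O_N^+)$ are the same for all $N$ \cite{Vo}, and the first $L_2$-Betti number of $\F O_N$ is zero \cite{Ve}. Brannan and Vergnioux \cite{BV} proved that $L_\infty(O_N^+)$ is strongly $1$-bounded in the sense of Jung \cite{Ju}. This separates it from the free group factors, but does not separate different values of $N$. For the free groups themselves, a recent preprint \cite{OA} shows that the factors are all isomorphic.

In this paper we show that the quantum case is different. Our invariant is Hayes's $1$-bounded entropy $h$ \cite{Ha}, which is finite exactly for the strongly $1$-bounded algebras.

\begin{thm}[Theorem \ref{thm:entropy} and Corollary \ref{cor:noniso}]\label{thm:main}
There are absolute constants $c>0$ and $N_0$ such that the following hold.
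\begin{enumerate}
\item For $N\ge N_0$, we have $c\sqrt N\le h(L_\infty(O_N^+))<\infty$.
\item Let $N\ge3$. For all sufficiently large $N'$, we have $L_\infty(O_N^+)\not\cong L_\infty(O_{N'}^+)$, and $C^*_p(\F O_N)\not\cong C^*_{p'}(\F O_{N'})$ for all $p,p'\in[2,\infty)$.
\item For $N\ge N_0$, the fundamental group of $L_\infty(O_N^+)$ is trivial.
\end{enumerate}
\end{thm}

To our knowledge, no two of these factors were previously known to be non-isomorphic, and no algebra with $0<h<\infty$ was known (see the discussion in \cite{HJK}). We do not prove that the factors are \emph{pairwise} non-isomorphic.

To prove (1) we must produce $e^{c\sqrt N d^2}$ well separated $d\times d$ matrix models of $O_N^+$. Lower bounds of this kind are usually obtained by integrating $\ell_2$-cocycles with free stochastic calculus, as in \cite{Sh}; see also \cite{Da}. Here every $\ell_2$-cocycle is inner, so only approximate cocycles are available, and moving along them violates the relations. We cancel the violation using the It\^o term of the noise itself. A small modulation of an approximate cocycle changes this term by an essentially arbitrary amount, at a much smaller cost in first order (Proposition \ref{prop:drift}). As a result the error can be halved infinitely often in finite total time (Theorem \ref{thm:correction}).

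The idea of cancelling an error by a quadratic term goes back to Nash \cite{Na}, and its random form resembles the Hessian descent of Montanari and Subag \cite{MS}. The operator $\Theta$ used below is a form of Vergnioux's reversing operator \cite{Ve}, which is also central to \cite{BV}. The cocycle of Section \ref{sec:cocycle} is modelled on that of Fima and Vergnioux \cite{FV}. We prove what we need about both.

Section \ref{sec:prelim} collects notation and estimates on Jones--Wenzl projections. Section \ref{sec:cocycle} constructs the cocycle and estimates its coefficients. Section \ref{sec:approx} treats approximate representations and proves the correction theorem. Section \ref{sec:app} contains the applications.

\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, $N$ is larger than a suitable absolute constant $N_0$. The constants $C$, $c$ and those in $O(\cdot)$ are absolute. We define $q\in(0,1)$ by $q+q^{-1}=N$ and put $\varrho=q^{1/2}$. We write $\Tr$ and $\tr$ for the usual and normalized matrix traces. For a tracial algebra $(\mc N,\tau)$ and $y\in M_N(\mc N)$, we put $\bar y=[y_{ij}^*]$ and $\tilde\tau(y)=(\tr\otimes\tau)(y)$. Inner products are linear in the second variable.

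\subsection{Orthogonal free quantum groups}
A \emph{solution} is a unitary $N\times N$ matrix of operators with self-adjoint entries. The algebra of $O_N^+$ is generated by a universal solution $w$. We write $M=L_\infty(O_N^+)$, with Haar trace $\tau$.

Let $H_1=\C^N$, $\cup=\sum_ie_i\otimes e_i$ and $\cap=\cup^*$. The irreducible representations are $w^{(n)}=w_1\cdots w_nP_n$, where subscripts denote tensor legs and $P_n$ is the Jones--Wenzl projection of $H_1^{\otimes n}$ onto $H_n$ \cite{Ba}. With $[n]=(q^{-n}-q^n)/(q^{-1}-q)$ we have
\[
d_n:=\dim H_n=[n+1],\qquad \gamma_n:=d_{n-1}/d_n=q(1+O(q^{2n})),\qquad \gamma_n\le q,\quad\gamma_0=0 .
\]
The trace of $P_n$ over its first or last leg is $\gamma_n^{-1}P_{n-1}$. Wenzl's recursion is
\begin{equation}\label{eq:wenzl}
P_n=P'-\gamma_{n-1}P'\cup_{12}\cap_{12}P',\qquad P'=1\otimes P_{n-1},
\end{equation}
and its mirror image also holds. Let $\iota_+:H_{n+1}\to H_1\otimes H_n$ be the inclusion, and let $\iota_-=\gamma_n^{1/2}(1\otimes P_n)(\cup\otimes P_{n-1})$. These isometries decompose $H_1\otimes H_n$. Their mirror images $\jmath_\pm:H_{n\pm1}\to H_n\otimes H_1$ decompose $H_n\otimes H_1$. For $Y\in B(H_1\otimes H_n)$ and signs $\sigma,\sigma'$, we write $Y^{\sigma\sigma'}=\iota_\sigma^*Y\iota_{\sigma'}$.

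We need the estimate of \cite[Appendix]{VV} with an absolute constant:
\begin{equation}\label{eq:VV}
\|(1^{\otimes a}\otimes P_{b+b'})(P_{a+b}\otimes1^{\otimes b'})-P_{a+b+b'}\|\le Cq^b .
\end{equation}
To see this, iterate \eqref{eq:wenzl} to get $P_n=P'\big(1+\sum_{k\ge1}(-1)^k\frac{d_{n-1-k}}{d_{n-1}}\cup_{12}\cap_{k,k+1}\big)$. Multiplying by $P_{1+b}\otimes1$ kills the terms with $k\le b$, and the $k$-th term has norm at most $Nq^k$. This proves the case $a=1$. The general case follows by absorbing one leg at a time and summing a geometric series.

We identify $B(H_{m'},H_m)$ with $H_{m'}\otimes H_m$, listing the legs of the source in reverse order. This representation contains $H_{2l}$ at most once. If it does, and $m+m'=2l+2k$, the embedding is
\[
\zeta\longmapsto\zeta_{m,m'}=P_m(1^{\otimes k}\otimes\zeta)P_{m'},
\]
where $\zeta\in H_{2l}$ is read as an operator from $m'-k$ legs to $m-k$ legs. We have $\Tr(\zeta_{m,m'}^*\zeta_{m,m'})=\theta_{m,m'}\|\zeta\|^2$, with $\theta_{m,m'}=1$ if $k=0$. The theta-net formula \cite{KL} gives
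\begin{equation}\label{eq:theta}
\frac{\theta_{m+1,m'+1}}{\theta_{m,m'}}=\frac{[k+1][k+2l+2]}{[m+1][m'+1]}=q^{-1}\big(1+O(q^{2k+2})\big).
\end{equation}

\subsection{Partial traces}
For $l\le n$, let $\Pi_l:B(H_n)\to B(H_l)$ be $d_l/d_n$ times the trace over the first $n-l$ legs. It is unital and completely positive. Let $\tr_0$ be the normalized trace over the first factor of $H_1\otimes H_n$.

\begin{lem}\label{lem:ptr}
Let $\mc N$ be a C$^*$-algebra, let $Y\in B(H_1\otimes H_n)\otimes\mc N$ be a contraction, and let $l\le n$. Then $\Pi_l\tr_0Y=\Pi_lY^{++}+O(q)$. If $l<n$, then
\[
(1+q^2)\,\Pi_l\tr_0Y=\Pi_lY^{++}+q^2\,\Pi_lY^{--}+O(q^{n-l}).
\]
\end{lem}

\begin{proof}
The $++$ block contributes $\frac{d_{n+1}}{Nd_n}\Pi_lY^{++}$, and $\frac{d_{n+1}}{Nd_n}=(1+q^2)^{-1}+O(q^{2n+2})$. Since $\tr_0(\iota_-\iota_-^*)=\gamma_n/N\le q^2$, the first formula follows from the Cauchy--Schwarz inequality.

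Put $r=n-l$ and $Q=P_{r+1}\otimes1$. By \eqref{eq:VV}, $Q(1\otimes P_n)=P_{n+1}+O(q^r)$. The trace over the first $r+1$ legs is cyclic for $Q$, and $d_ld_{r+1}\le Cd_{n+1}$. Since $Q\iota_+=\iota_+$ and $\|Q\iota_-\|\le Cq^r$, the mixed blocks contribute $O(q^r)$. Replacing $P_{n+1}$ by $Q$ and tracing out the first leg of $Q$ also gives
\[
\Pi_l\big(P_{n+1}(1\otimes Z)P_{n+1}\big)=\Pi_lZ+O(q^{r})\|Z\|\qquad(Z\in B(H_n)\otimes\mc N).
\]
Apply this with $n-1$ in place of $n$ to $\tr_0(\iota_-Y^{--}\iota_-^*)=\frac{\gamma_n}NP_n(1\otimes Y^{--})P_n$.
\end{proof}

\subsection{$1$-bounded entropy}\label{sec:hdef}
For a weak$^*$ neighbourhood $\mc O$ of the law of $(w_{ij})$, let $\Gamma_d(\mc O)$ be the set of $N^2$-tuples of self-adjoint $d\times d$ matrices of norm at most $2$ whose law lies in $\mc O$. We view such a tuple as an element of $M_{Nd}(\C)$ with its normalized norm $\|\cdot\|_2$. Let $n_\eta(\mc O,d)$ be the least number of $U(d)$-conjugacy orbits in $\Gamma_d(\mc O)$ whose $\eta$-neighbourhoods cover it. Then
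\[
h(M)=\sup_{\eta>0}\ \inf_{\mc O}\ \limsup_{d\to\infty}\ d^{-2}\log n_\eta(\mc O,d).
\]
This number depends only on the tracial von Neumann algebra, and $h(M)<\infty$ if and only if $M$ is strongly $1$-bounded \cite{Ha}. So $h(M)<\infty$ for $N\ge3$ by \cite{BV}. We also use that $M$ is Connes embeddable for $N\ge4$ \cite{BCV}.

\section{A cocycle and its coefficients}\label{sec:cocycle}

\subsection{The regular representation}
Let $\mc C_n=B(H_1\otimes H_n)$, with legs numbered $0,\dots,n$ and inner product $\tr(Y^*Y')$. Let $\mc C=\bigoplus_{n\ge0}\mc C_n$ be the algebraic orthogonal sum. By the identification above, $\mc C$ is a unitary representation of $O_N^+$. For $R\in B(H_1\otimes H_n\otimes H_1)$, let $[R]\in\mc C_{n+1}\oplus\mc C_{n-1}$ be the pair of compressions of $R$ by $1\otimes\jmath_\pm$. Then
\begin{equation}\label{eq:loss}
\|[R]\|^2\le CN^2\tr(R^*R).
\end{equation}
Define $\Lambda_{aj}Y=[\,Y\otimes\kb ja\,]$.

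A \emph{circular matrix} is an $N\times N$ matrix $S$ of free circular elements of variance $1/N$. If $S$ is free from $M$, then by Schur orthogonality
\begin{equation}\label{eq:T0}
\mc T(Y)=\Tr\big(w^{(n)*}S_0\,w^{(n)}Y\big)\qquad(Y\in\mc C_n)
\end{equation}
defines an isometry of $\mc C$ into $L_2$. It satisfies $\mc T(\Lambda_{aj}Y)=\sum_kw_{ka}\mc T(Y)w_{kj}$. Hence $\Lambda=[\Lambda_{aj}]$ is a solution.

Let $\pi$ be any solution acting on a Hilbert space $H$, and let $y\in M_N(H)$. Define
\[
(\Theta y)_{ij}=\sum_a\pi_{aj}\,y_{ai},\qquad F_y(Y)=\Tr(Y\,\pi_n\cdots\pi_1\,y_0)\in H\quad(Y\in\mc C_n).
\]
The operator $\Theta$ is unitary, and $\Theta y=-y$ is the cocycle equation. We have $F_y\Lambda_{aj}=\pi_{aj}F_y$ and $F_y(\mathsf e_{ij})=y_{ij}$, where $\mathsf e_{ij}=\kb ji\in\mc C_0$.

Expanding the definitions gives $F_{\Theta y}=F_y\Theta'$ for the following intertwiner $\Theta'$ of $\mc C$. Given $Y\in\mc C_n$, move leg $0$ of the source to the front of the target, obtaining $\tilde Y:H_n\to H_1\otimes H_1\otimes H_n$. Then $\Theta'Y\in\mc C_{n+1}\oplus\mc C_{n-1}$ is the pair of compressions of $\tilde Y\cap$ by $1\otimes\iota_\pm$, where $\cap$ acts on the first two legs. Taking $y=S$, for which $\Theta^{\pm1}S$ is again a circular matrix free from $M$, shows that $\Theta'$ is unitary. Taking adjoints of matrices conjugates $\Theta$ and $\Theta'$ to their inverses. We call this the \emph{mirror symmetry}.

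For $\psi,\psi'\in M_N(\mc C)$ we put
\begin{equation}\label{eq:ip}
\ip\psi{\psi'}=\Big[\sum_i\ip{\psi_{ij}}{\psi'_{ij'}}\Big]_{j,j'},\qquad\|\psi\|^2=\|\ip\psi\psi\|.
\end{equation}
We call $\psi$ \emph{equivariant} if $e_i\otimes e_j\mapsto\psi_{ij}$ is an intertwiner. In that case $\ip\psi\psi$ is scalar, $\Theta\psi$ is equivariant with the same norm, and $F_\psi$ is an intertwiner.

\subsection{The cocycle}
For $n\ge1$ define equivariant unit vectors $o_n^\pm\in M_N(\mc C_n)$ by
\[
(o_n^+)_{ij}=\lambda_n\,\iota_+P_{n+1}(1\otimes e_i\otimes e_j)\iota_-^*,\qquad\lambda_n^2=N^2\gamma_{n+1},\qquad(o_n^-)_{ij}=(o_n^+)_{ji}^* .
\]
Then $(\Theta o_n^+)_{ij}=[r_{ij}]$, where
\begin{equation}\label{eq:rladder}
r_{ij}=\lambda_n(P_{n+1}\otimes1)(1\otimes e_i\otimes e_j)(\iota_-^*\otimes1).
\end{equation}
We have $(\iota_-^*\otimes1)\iota_-=(\gamma_n/\gamma_{n+1})^{1/2}P_n$, where the right-hand $\iota_-$ maps into $H_1\otimes H_{n+1}$. So the $+-$ block of $\Theta o_n^+$ in $\mc C_{n+1}$ is $(\gamma_n/\gamma_{n+2})^{1/2}o_{n+1}^+$. Unitarity and the mirror symmetry now give
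\begin{equation}\label{eq:shift}
\Theta^{\pm1}o_n^\pm=o_{n+1}^\pm+O(q^n).
\end{equation}
Put
\[
\omega_L=L^{-1/2}\sum_{n=L+1}^{2L}(-1)^no_n^+ .
\]
Then $\ip{\omega_L}{\omega_L}=1$, $\sum_i(\omega_L)_{ii}=0$ and $\|(1+\Theta)\omega_L\|\le CL^{-1/2}$. Let $\omega=(\omega_L)_L$, taken in a Hilbert space ultrapower of $\mc C$, and let $F=F_\omega$. Then
\begin{equation}\label{eq:Frel}
F\Theta'=-F,\qquad F(1\otimes Z)=0\quad(Z\in B(H_n)).
\end{equation}
The form $\ip{F\,\cdot}{F\,\cdot}$ is a limit of invariant forms, so it is invariant. Therefore $F$ maps different isotypic components of $\mc C$ to orthogonal subspaces.

Fix $l$. Let $\mathsf i_n^{\sigma\sigma'}:H_{2l}\to\mc C_n$ be the isometry that is a positive multiple of $\zeta\mapsto\iota_\sigma\zeta_{n+\sigma,n+\sigma'}\iota_{\sigma'}^*$, or zero if that block does not contain $H_{2l}$. Put $f_n^{\sigma\sigma'}=F\mathsf i_n^{\sigma\sigma'}$. Each $f_n^{\sigma\sigma'}$ is a multiple of an isometry.

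\begin{lem}\label{lem:waves}
If $l=0$, all $f_n^{\sigma\sigma'}$ vanish. If $l\ge1$, then $\|f_n^{\sigma\sigma'}\|\le C$ for all $n$, and for $n\ge l$,
\[
\|f_n^{\pm\pm}\|\le C\varrho^{\,n-l+1},\qquad\|f_{n+1}^{\pm\mp}+f_n^{\pm\mp}\|\le Cq^{\,n-l+1}.
\]
In particular, the restriction of $F$ to each $\mc C_n$ has norm at most $C$.
\end{lem}

\begin{proof}
Let $n\ge l$ and $k=n-l$. Let $m_n$ be the largest of the norms $\|f_{n'}^{\sigma\sigma'}\|$ with $n'\le n$. We derive three relations.

First take $l\ge1$ and $Y=\iota_+\zeta_{n+1,n-1}\iota_-^*$. Then $\tilde Y=\gamma_n^{1/2}(1\otimes\zeta_{n+1,n-1})P_n$. So the $+-$ block of $\Theta'Y$ in $\mc C_{n+1}$ is $(\gamma_n/\gamma_{n+1})^{1/2}\zeta_{n+2,n}$. By \eqref{eq:theta}, it carries the proportion $\gamma_n\theta_{n+2,n}/\theta_{n+1,n-1}=1+O(q^{2k+2})$ of $\|Y\|^2$. Since $\Theta'$ is unitary, $\Theta'\mathsf i_n^{+-}=\mathsf i_{n+1}^{+-}+O(q^{k+1})$. By \eqref{eq:Frel} and the mirror symmetry,
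\begin{equation}\label{eq:w1}
\|f_{n+1}^{\pm\mp}+f_n^{\pm\mp}\|\le Cq^{k+1}m_{n+1}.
\end{equation}

Next take $Y=1\otimes\zeta_{n,n}$, so that $FY=0$. Its $++$ block carries the proportion $\theta_{n+1,n+1}/(N\theta_{n,n})$ of $\|Y\|^2$. Each of $\iota_+^*Y$ and $Y\iota_+$ carries the proportion $d_{n+1}/(Nd_n)$. Both numbers equal $(1+q^2)^{-1}+O(q^{2k+2})$. So the mixed blocks carry $O(q^{2k+2})$ and the $--$ block carries at most $q^2$. Hence
\begin{equation}\label{eq:w2}
\|f_n^{++}\|\le Cq\|f_n^{--}\|+Cq^{k+1}m_n .
\end{equation}

For the same $Y$ we also have $F\Theta'Y=0$. Here $\Theta'Y$ consists of the $--$ block $\gamma_{n+1}^{-1}\zeta_{n,n}$ in $\mc C_{n+1}$ and the $++$ block $\gamma_n\zeta_{n,n}$ in $\mc C_{n-1}$. Comparing their norms gives
\begin{equation}\label{eq:w3}
\|f_{n+1}^{--}\|\le q\|f_{n-1}^{++}\|.
\end{equation}

If $l=0$ there are no mixed blocks, so the last term in \eqref{eq:w2} is absent. Then all $f_n^{\sigma\sigma'}$ vanish by induction.

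Let $l\ge1$. The $H$-valued matrix $\pi_n\cdots\pi_1\omega_0$ on $H_1\otimes H_n$ has orthonormal rows and orthonormal columns. Summing $\|FY\|^2$ over an orthonormal basis of one block therefore gives
\[
d_{2l}\|f_n^{\sigma\sigma'}\|^2\le Nd_n\min(d_{n+\sigma},d_{n+\sigma'}).
\]
This bounds $f_{l-1}^{++}$ and $f_l^{\pm\mp}$ by $C$. With \eqref{eq:w2} it follows that $m_l\le C$. The relations \eqref{eq:w1}--\eqref{eq:w3} give $m_{n+1}\le m_n/(1-Cq^{k+1})$, so $m_n\le C$ for all $n$. Finally, \eqref{eq:w2} and \eqref{eq:w3} give $\|f_n^{++}\|\le Cq^2\|f_{n-2}^{++}\|+Cq^{k+1}$, and the stated decay follows by induction.
\end{proof}

\subsection{The coefficient kernel}\label{sec:kernel}
Define $\phi_n\in M_N(\mc C_n)$ by $\ip Y{(\phi_n)_{ij}}=\ip{FY}{\omega_{ij}}$ for $Y\in\mc C_n$. Since $F$ intertwines $\Lambda$ with its ultrapower, the formal sum $\phi=\sum_n\phi_n$ satisfies $\Theta\phi=-\phi$. Only $l=1$ contributes to $\phi$. By equivariance,
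\[
(\phi_0)_{ij}=(1-N^{-2})^{-1}(\mathsf e_{ij}-N^{-1}\delta_{ij}1).
\]
For $l=1$ we have $\Theta'\mathsf i_0^{++}=\mathsf i_1^{+-}$ exactly, and similarly for its mirror image. So $f_1^{\pm\mp}=-f_0^{++}$, and Lemma \ref{lem:waves} gives, for $n\ge1$,
\begin{equation}\label{eq:phi}
\phi_n=(-1)^n(t_n^+o_n^++t_n^-o_n^-)+O(\varrho^n),\qquad t_n^\pm=1+O(q),\quad|t_{n+1}^\pm-t_n^\pm|\le Cq^n .
\end{equation}

For an integer $K\ge2$, let $\chi_n$ equal $1$ for $n\le K$, equal $0$ for $n\ge2K$, and be linear in between. Put $\kappa=\sum_n\chi_n\phi_n$. The $\mc C_n$ component of $(1+\Theta)\kappa$ is that of
\[
(\chi_{n-1}-\chi_n)\Theta\phi_{n-1}+(\chi_{n+1}-\chi_n)\Theta\phi_{n+1}.
\]
So \eqref{eq:shift} and \eqref{eq:phi} yield
\begin{equation}\label{eq:dkappa}
(1+\Theta)\kappa=\frac1K\sum_\pm c_\pm\sum_{n\in I_\pm}(-1)^no_n^\pm+\mathrm{rem}.
\end{equation}
Here $|c_\pm|\le2$, the $I_\pm$ are intervals in $[K,2K]$, and the norms of the components of $\mathrm{rem}$ sum to $O(1/K)$. In particular,
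\begin{equation}\label{eq:kappa}
\|\kappa\|\le CK^{1/2},\qquad\|(1+\Theta)\kappa\|\le CK^{-1/2},\qquad\ip{\mathsf e}\kappa=1 .
\end{equation}

\section{Correcting approximate representations}\label{sec:approx}

Let $\mc M$ be the free product of $M$ with the algebras of a circular matrix $S^0$, a circular matrix Brownian motion $(S_t)$, and a semicircular Brownian motion $(s_t)$. Let $\mc M_t$ be generated by $M$, $S^0$ and the two motions up to time $t$.

The coproduct of $M$ extends to a trace-preserving coaction $\delta:\mc M\to M\bar\otimes\mc M$ that fixes the other generators. Indeed, in $M\bar\otimes\mc M$ the image of the coproduct is free from those generators over $M\otimes1$, and all the conditional expectations involved are scalar. The classical group $O_N$ also acts on $\mc M$, by
\[
\beta_O(w)=wO,\qquad\beta_O(S)=O^TSO,\qquad\beta_O(s)=s .
\]
An element $A\in B(H',H_m)\otimes\mc M$ is \emph{covariant} if $\delta(A)=w^{(m)}A$, with $w^{(m)}$ in the first tensor factor of $M\bar\otimes\mc M$.

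\begin{defn}
An \emph{$\eps$-solution} is a covariant matrix $u\in M_N(\mc M)$ with self-adjoint entries such that $\beta_O(u)=uO$ for all $O\in O_N$ and $\|u^*u-1\|\le\eps$.
\end{defn}

The following theorem is the main result of this section.

\begin{thm}\label{thm:correction}
There is an absolute constant $c_0>0$ with the following property. For every $(c_0/N)$-solution $u_0\in M_N(\mc M_0)$ there is a covariant solution $u_\infty\in M_N(\mc M)$ whose conditional expectation onto $\mc M_0$ is $\gamma u_0$, for some scalar $\gamma\ge1/2$.
\end{thm}

Until Section \ref{sec:proof}, we fix $\mc N=\mc M_t$ and an $\eps$-solution $u\in M_N(\mc N)$ with $\eps\le2/N$. We put
\[
E=u^*u-1,\qquad V=u|u|^{-1}.
\]
The matrix $V$ is a covariant unitary, $\|V-u\|\le\eps$, and $VEV^*=uu^*-1$. We write $S,s$ for normalized Brownian increments after time $t$, and $\E$ for the conditional expectation onto $\mc N$.

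Let $\mc N^\delta$ be the fixed point algebra of $\delta$, and let
\[
\mc A=\{y\in M_N(\mc N^\delta):\beta_O(y)=O^TyO\text{ for all }O\in O_N\}.
\]
This algebra contains $E$. Everything below is defined by formulas that commute with $O_N$, and the lemmas are stated for such objects. Consequently, whenever we obtain an element of $M_N(\C)$ by applying $\tau$, it is a multiple of the identity.

\subsection{Higher representations}

\begin{lem}\label{lem:normal}
There are covariant unitaries $V^{(n)}\in B(H_n)\otimes\mc N$, with $V^{(0)}=1$ and $V^{(1)}=V$, such that
\begin{align}
V^{(n)}V_{n+1}\,\jmath_\pm&=\jmath_\pm V^{(n\pm1)}+O(\eps),\label{eq:outer}\\
V_0V^{(n)}\,\iota_\pm&=\iota_\pm V^{(n\pm1)}+O((n+1)\eps).\label{eq:inner}
\end{align}
Each $V^{(n)}$ is a norm-Lipschitz function of $u$.
\end{lem}

\begin{proof}
We have $\|u_1u_2\cup-\cup\|^2=\|\Tr((uu^*-1)^2)\|\le N\eps^2$, and similarly for $\cap u_1u_2$. So $V_1V_2$ fixes $N^{-1/2}\cup$ up to $O(\eps)$.

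Given $V^{(n)}$, put $\bV=V^{(n)}V_{n+1}$ and $\ell_n=\|\bV\jmath_--\jmath_-V^{(n-1)}\|$. Both off-diagonal blocks of the unitary $\bV$ have norm at most $\ell_n$. Let $V^{(n+1)}$ be the polar part of $\jmath_+^*\bV\jmath_+$. It is covariant and differs from $\jmath_+^*\bV\jmath_+$ by at most $\ell_n^2$. With $p=\jmath_-\jmath_-^*$, we get
\[
V^{(n+1)}P_{n+1}=P_{n+1}\bV-(P_{n+1}\bV p)\,p+O(\ell_n^2).
\]
Multiply on the right by $V_{n+2}\,\gamma_{n+1}^{1/2}\cup_{n+1,n+2}$. The first term gives $\jmath_-V^{(n)}+O(\eps)$. The second has norm at most $\ell_n\gamma_{n+1}^{1/2}\|p\cup_{n+1,n+2}\|=\ell_n(\gamma_{n+1}\gamma_n)^{1/2}$. Thus
\[
\ell_{n+1}\le C\eps+q\ell_n+C\ell_n^2 .
\]
Since $\ell_1\le C\eps$, we get $\ell_n\le C\eps$ for all $n$, which proves \eqref{eq:outer}. By induction, $V^{(n)}P_n$ is within $Cn\eps$ of both $V_1\cdots V_nP_n$ and $P_nV_1\cdots V_n$. This gives \eqref{eq:inner}.
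\end{proof}

\subsection{Noises}
We give $\mc C\odot\mc N^\delta$ the $\mc N^\delta$-valued inner product $\tr(Y^*Y')$, and use \eqref{eq:ip} for matrices over it. We extend $\mc T$ and $\Theta$ to this module. For $Y\in\mc C_n\odot\mc N^\delta$ and $\psi\in M_N(\mc C_n\odot\mc N^\delta)$, put
\[
\mc T(Y)=\Tr\big(V^{(n)*}S_0V^{(n)}Y\big),\qquad(\Theta\psi)_{ij}=[r_{ij}],\qquad r_{ij}=\sum_aV_{n+1}^*\psi_{ai}V_{n+1}\,\kb ja_{n+1}.
\]
For scalar $\psi$ this is the earlier $\Theta$. Every $F_y\otimes\mathrm{id}$ with $y\in M_N(\mc C)$ commutes with $\Theta$. Also
\begin{equation}\label{eq:rnorm}
\Big[\sum_i\tr(r_{ij}^*r_{ij'})\Big]_{j,j'}=V^*\big(\tr\ip\psi\psi\big)V .
\end{equation}

Let $\xi$ be a matrix that is linear in $S,S^*,s$ with coefficients in $\mc N$. We define $\|\xi\|_*$ to be the least constant such that
\[
\E(\xi^*y\xi)\le\|\xi\|_*^2\,\tilde\tau(y)\quad\text{and}\quad\E(\xi y\xi^*)\le\|\xi\|_*^2\,\tilde\tau(y)\qquad(0\le y\in\mc A).
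\]
This is a seminorm, and $\|a\xi b\|_*\le\|a\|\|\xi\|_*\|b\|$ for $a,b\in\mc A$.

\begin{lem}\label{lem:gram}
For finitely many $m$, let $A_m\in B(H'_m,H_m)\otimes\mc N$ be covariant contractions, and let $\rho_{m,ij}\in B(H_1\otimes H'_m,H_1\otimes H_m)\otimes\mc N$ be covariant in the $H_m$ leg. Put
\[
\xi_{ij}=\sum_m\Tr(A_m^*S_0\,\rho_{m,ij}),\qquad G=\Big[\sum_{m,i}\frac{\Tr(\rho_{m,ij}^*\rho_{m,ij'})}{Nd_m}\Big]_{j,j'} .
\]
Then $\|\xi\|_*^2\le\|G\|$. In particular, $\|\mc T\psi\|_*\le\|\psi\|$. Moreover,
\[
\E\big(\mc T(Y)^*\mc T(Y')\big)=\ip Y{Y'},\qquad\E\big(\mc T(Y)\mc T(Y')^*\big)=\tau\ip{Y'}Y .
\]
\end{lem}

\begin{proof}
Let $X,X'$ be covariant columns for $H_m$ and $H_{m'}$, and let $y\in\mc N^\delta$. Since $\delta$ preserves the trace, Schur orthogonality gives
\begin{equation}\label{eq:schur}
\tau(X_\nu\,y\,X_{\nu'}'^*)=\delta_{mm'}\delta_{\nu\nu'}\,d_m^{-1}\,\tau(y\,X'^*X).
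\end{equation}
This gives the last two formulas, because $V^{(n)}$ is unitary. It also shows that different $m$ do not interact, so we drop the index $m$.

Let $\rho_{ij}^\alpha$ be the restriction of $\rho_{ij}$ to the basis vector $\alpha$ of $H'$. For $0\le y\in\mc A$, \eqref{eq:schur} gives
\begin{align*}
\E(\xi^*y\xi)_{jj'}&=\frac1{Nd}\sum\tau\big(y_{ii'}(A^*A)_{\alpha'\alpha}\big)\Tr\big(\rho_{ij}^{\alpha*}\rho_{i'j'}^{\alpha'}\big),\\
\E(\xi y\xi^*)_{ii'}&=\frac1{Nd}\sum\tau\big(y_{jj'}\Tr(\rho_{i'j'}^{\alpha'*}\rho_{ij}^{\alpha})\big)(A^*A)_{\alpha\alpha'} .
\end{align*}
Both expressions are monotone in $A^*A$, so we may replace it by $1$. The first then becomes $\tilde\tau(y)G$. The second becomes a scalar matrix, which equals its normalized trace $\tilde\tau(yG)$.
\end{proof}

\begin{lem}\label{lem:transport}
Let $\psi=\omega_L+\psi'$ with $\psi'\in M_N(\mc C\odot\mc N^\delta)$ and $\|\psi'\|\le1$. Put $v_0=u\,\mc T\psi$ and $v=v_0+\bar v_0$. Then $v$ is covariant with self-adjoint entries, and
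\begin{align*}
\E(v^*v)&=\ip\psi\psi+\tilde\tau\ip\psi\psi+O(\eps),\\
\|u^*v+v^*u\|_*&\le C\big(\|(1+\Theta)\psi\|+\eps+N\eps\|\psi'\|\big).
\end{align*}
\end{lem}

\begin{proof}
Since $S$ is circular, $\E(v^*v)=\E(v_0^*v_0)+\E(\bar v_0^*\bar v_0)$. The first term is $\ip\psi\psi+O(\eps)$ by Lemma \ref{lem:gram}. The $(j,j')$ entry of the second is $\sum_{a,a'}\tau\ip{\psi_{a'j'}}{\psi_{aj}}(u^*u)_{aa'}$. This is a completely positive function of $u^*u$, and it takes the value $\tilde\tau\ip\psi\psi$ at $1$. The first formula follows.

We have $u^*v+v^*u=D+D^*$, where $D=u^*u\,\mc T\psi+v_0^Tu$. Because the entries of $u$ are self-adjoint, $v_0^Tu=X|u|$, where
\[
X_{ij}=\sum_n\Tr(\mathbf u^*S_0\bV\,r_{n,ij}),\qquad\mathbf u=V^{(n)}u_{n+1},\quad\bV=V^{(n)}V_{n+1},
\]
and $r_n$ is formed from the $n$-th component of $\psi$. Let $\bV'=\sum_\pm\jmath_\pm V^{(n\pm1)}\jmath_\pm^*$. Replacing both $\mathbf u$ and $\bV$ by $\bV'$ turns $X$ into $\mc T\Theta\psi$. So it suffices to show that
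\[
\|X-\mc T\Theta\psi\|_*\le C\eps(1+N\|\psi'\|).
\]

Write $\mathbf u=\bV'+\Delta_1$ and $\bV=\bV'+\Delta_2$, where $\|\Delta_i\|\le C\eps$. The difference is a sum of three terms, containing $\Delta_1^*S_0\bV'$, $\bV'^*S_0\Delta_2$ and $\Delta_1^*S_0\Delta_2$. Insert $1=\jmath_+\jmath_+^*+p$ next to $S_0$, where $p=\jmath_-\jmath_-^*$, and apply Lemma \ref{lem:gram} and \eqref{eq:rnorm}. The parts containing $\jmath_+$ are $O(\eps)$. The parts containing $p$ carry the weight $1/(Nd_{n-1})$, so they are at most $CN$ times larger. This gives $O(N\eps\|\psi'\|)$ for $\psi'$, and $O(N\eps^2)=O(\eps)$ for the third term of $\omega_L$.

For the first two terms of $\omega_L$, we may replace $r$ by $pr$ and by $rp$ respectively. Take $r$ as in \eqref{eq:rladder}. The operator $\sum_{i,j}r_{ij}r_{ij}^*$ acts trivially on the last leg, and $r_{ij}^*r_{ij}\le\lambda_n^2\,\iota_-\iota_-^*\otimes1$. The trace of $p$ over the last leg is $\gamma_n$. Therefore
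\[
\frac1{N^2d_{n-1}}\sum_{i,j}\Tr(r_{ij}^*pr_{ij})=1,\qquad\frac1{N^2d_{n-1}}\sum_{i,j}\Tr(pr_{ij}^*r_{ij}p)\le\lambda_n^2\gamma_n\le C .
\]
The matrices $G$ in Lemma \ref{lem:gram} are scalar here, so these two terms are $O(\eps)$.
\end{proof}

\subsection{Prescribing the It\^o term}
Call a self-adjoint $W\in\mc A$ \emph{closed} if $\tr W=\tr(VWV^*)$. The error $E$ is closed, since
\[
\Tr(u^*u)=\sum_{i,j}u_{ij}^2=\Tr(uu^*).
\]
Fix a closed $W$ and put
\begin{gather*}
x=\tr W,\qquad W^\circ=W-\tfrac12(x+V^*xV),\\
\bx_n=V^{(n)*}xV^{(n)},\qquad\bW_n=V^{(n)*}W^\circ_0\,V^{(n)}\in\mc C_n\odot\mc N^\delta .
\end{gather*}
The next lemma says that the partial traces of the diagonal blocks of $\bW_n$ telescope.

\begin{lem}\label{lem:telescope}
Assume $\|W\|\le1$ and fix $l\ge0$. Write $\approx$ for equality up to $O(\varrho^{\,n-l+1}+(n+1)\eps)$. There are $g_n\in B(H_l)\otimes\mc N$, for $n\ge l$, such that $\|g_n\|\le1$,
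\[
g_n=\tfrac12\Pi_l\bx_n+O(\varrho+(n+1)\eps),
\]
and
\[
\Pi_l\bW_n^{++}\approx g_n-g_{n+1}\quad(n\ge l),\qquad\Pi_l\bW_n^{--}\approx g_{n-1}-g_n\quad(n>l).
\]
\end{lem}

\begin{proof}
Let $Y_n=V^{(n)*}W_0V^{(n)}$. Put $a_n=\Pi_lY_n^{++}$, $b_n=\Pi_lY_n^{--}$ and $x_n=\Pi_l\bx_n$, with $a_{-1}=0$. Since $\tr_0Y_n=\bx_n$, Lemma \ref{lem:ptr} gives $x_l\approx a_l$ and
\begin{equation}\label{eq:R1}
(1+q^2)x_n\approx a_n+q^2b_n\qquad(n>l).
\end{equation}
Let $W'=VWV^*$. By \eqref{eq:inner}, $Y_n^{\sigma\sigma}$ is the conjugate of $(W'\otimes P_n)^{\sigma\sigma}$ by $V^{(n+\sigma)}$, up to $O((n+1)\eps)$. By \eqref{eq:wenzl},
\[
(W'\otimes P_n)^{--}=\gamma_n\Tr W'-\gamma_n\gamma_{n-1}(W'\otimes P_{n-2})^{++}.
\]
As $W$ is closed, $\Tr W'=Nx$. Hence $b_n\approx(1+q^2)x_{n-1}-q^2a_{n-2}$ for $n>l$. Together with \eqref{eq:R1}, this gives $b_{l+1}\approx a_l$ and $b_n-a_{n-1}\approx q^2(b_{n-1}-a_{n-2})$ for $n\ge l+2$. By induction,
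\begin{equation}\label{eq:R2}
b_n\approx a_{n-1}\quad(n>l),\qquad(1+q^2)x_n\approx a_n+q^2a_{n-1}\quad(n\ge l).
\end{equation}

We now compute the effect of the two subtracted terms. Conjugating $x$ by $V^{(n)}$ gives $1\otimes\bx_n$. Its $--$ block is $\Pi_{n-1}\bx_n$, and by Lemma \ref{lem:ptr} its $++$ block has image $\approx x_n$ under $\Pi_l$. Conjugating $V^*xV$ gives diagonal blocks $\approx\bx_{n\pm1}$, by \eqref{eq:inner}. Therefore
\[
\Pi_l\bW_n^{++}\approx a_n-\tfrac12(x_n+x_{n+1}),\qquad\Pi_l\bW_n^{--}\approx a_{n-1}-\tfrac12(x_{n-1}+x_n).
\]
By \eqref{eq:R2}, the lemma holds with $g_n=(a_n-q^2a_{n-1})/(2+2q^2)$.
\end{proof}

Let $\bW$ act on $\mc C\odot\mc N^\delta$ by multiplying the $n$-th component on the left by $\bW_n$.

\begin{prop}\label{prop:drift}
Let $K\ge2$, and let $\kappa$ be as in Section \ref{sec:kernel}. For a suitable $L\ge\eps^{-2}$, depending only on $N$, $K$ and $\eps$, the elements
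\[
\psi_1=(F_{\omega_L}\otimes\mathrm{id})(\bW\kappa),\qquad z=\frac1K\sum_{n=K}^{2K-1}\Pi_0\bx_n
\]
satisfy $\|z\|\le\|W\|$, $\|\psi_1\|\le CK\|W\|$, and
\begin{align}
\big\|\ip{\omega_L}{\psi_1}-W+\tfrac12(z+V^*zV)\big\|&\le C(\varrho+K^2\eps)\|W\|,\label{eq:S}\\
\|(1+\Theta)\psi_1\|&\le C(K^{-1/2}\log K+NK^2\eps)\|W\|.\label{eq:K}
\end{align}
\end{prop}

\begin{proof}
We may assume $\|W\|=1$. We have $\omega_L=F_{\omega_L}(\mathsf e)$ and $(1+\Theta)\psi_1=F_{\omega_L}(1+\Theta)\bW\kappa$. So all the estimates concern the form $\ip{F_{\omega_L}\cdot}{F_{\omega_L}\cdot}$ on the finite-dimensional space $\bigoplus_{n\le2K+1}\mc C_n$. Choosing $L$ along the ultrafilter, we may replace $F_{\omega_L}$ by $F$. The bound on $\psi_1$ then follows from Lemma \ref{lem:waves}, and the bound on $z$ is clear.

\emph{Proof of \eqref{eq:S}.} By the definition of $\phi$,
\[
\ip\omega{\psi_1}=\sum_n\chi_n\ip{\phi_n}{\bW_n\phi_n}.
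\]
The term $n=0$ is $W^\circ+O(q^2)$. For $n\ge1$ we use \eqref{eq:phi}. The cross terms between $o_n^+$ and $o_n^-$ vanish, because these operators have orthogonal sources. Tracing out legs, and using the mirror image of \eqref{eq:wenzl} for the second formula, gives
\begin{align*}
\ip{o_n^+}{\bW_no_n^+}&=\Pi_1\bW_n^{++},\\
\ip{o_n^-}{\bW_no_n^-}&=(1+\gamma_n\gamma_{n-1})\,\Pi_0\bW_n^{--}-\gamma_n\gamma_{n-1}\,\Pi_1\bW_n^{--}.
\end{align*}
Apply Lemma \ref{lem:telescope} with $l=0$ and $l=1$, and sum by parts. The coefficients $|t_n^\pm|^2-1$ and $\gamma_n\gamma_{n-1}$ have size and total variation $O(q)$. So, up to $O(\varrho+K^2\eps)$, the terms $n\ge1$ add up to
\[
\frac12\Big(V^*xV-\frac1K\sum_{n=K}^{2K-1}\Pi_1\bx_{n+1}\Big)+\frac12(x-z).
\]
By \eqref{eq:outer}, $V_{n+1}^*\bx_nV_{n+1}=\sum_\pm\jmath_\pm\bx_{n\pm1}\jmath_\pm^*+O(\eps)$. Taking the normalized trace over $H_n$ gives $V^*(\Pi_0\bx_n)V=\Pi_1\bx_{n+1}+O(q^2+\eps)$. This proves \eqref{eq:S}.

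\emph{Proof of \eqref{eq:K}.} By \eqref{eq:outer}, $V_{n+1}^*\bW_nV_{n+1}=\sum_\pm\jmath_\pm\bW_{n\pm1}\jmath_\pm^*+O(\eps)$. With \eqref{eq:loss} and \eqref{eq:rnorm}, this shows that
\[
\|F(\Theta\bW\kappa-\bW\Theta\kappa)\|\le CNK\eps .
\]
Let $F_l$ be $F$ composed with the projection onto the $H_{2l}$-isotypic component. The $F_l$ have orthogonal ranges, and only $l\le2K+1$ matter. By \eqref{eq:dkappa}, it suffices to prove, for each $l\ge1$ and each interval $I\subset[K,2K]$, that
\begin{equation}\label{eq:goal}
\Big\|\sum_{n\in I}(-1)^nF_l(\bW_no_n^\pm)\Big\|\le C(\log K+K^2\eps).
\end{equation}

Choose an integer $k_0\le C\log K$ with $NK\varrho^{\,k_0}\le1$, and put $n_0=l+k_0$. The terms with $n<l-1$ vanish, and those with $l-1\le n\le n_0$ contribute $O(\log K)$.

Let $n>n_0$. The element $\bW_no_n^\pm$ has a $\pm\mp$ block and a diagonal block. By Lemma \ref{lem:waves}, the diagonal block contributes $O(1/K)$, and $(-1)^nf_n^{\pm\mp}=f+O(1/K)$ for a bounded map $f$ that does not depend on $n$. We claim that
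\begin{equation}\label{eq:descend}
(\mathsf i_n^{\pm\mp})^*(\bW_no_n^\pm)=(\mathsf i_{n_0}^{\pm\mp})^*\big(\iota_\pm(\Pi_{n_0\pm1}\bW_n^{\pm\pm})\iota_\pm^*\,o_{n_0}^\pm\big)+O(1/K).
\end{equation}
Pair the $(i,j)$ entry of the left side with $\zeta\in H_{2l}$. The result is $\lambda_n(Nd_n\theta_{n+1,n-1})^{-1/2}$ times
\[
\Tr\big((1\otimes\zeta)^*\bW_n^{++}(1\otimes e_i\otimes e_j)\big)\quad\text{or}\quad\Tr\big((1\otimes\zeta)^*\bW_n^{--}(1\otimes e_j\otimes e_i)^*P_{n+1}\big).
\]
In the second expression, $\bW_n^{--}$ absorbs $P_{n-1}$ on both sides. So by \eqref{eq:VV} we may replace $P_{n+1}$ by $1\otimes P_{n_0+1}$, with an error of norm $O(q^{n_0-1})$. We may also insert $P_{n-l}$ on the first $n-l$ legs of $1\otimes\zeta$. Since $d_{n-l}\le C\theta_{n+1,n-1}$, the Cauchy--Schwarz inequality shows that this error changes the left side of \eqref{eq:descend} by $O(Nq^{k_0})$.

In both expressions the first $n-n_0$ legs of $\bW_n^{\pm\pm}$ are now simply traced out. This gives $(d_{n\pm1}/d_{n_0\pm1})\Pi_{n_0\pm1}\bW_n^{\pm\pm}$. By \eqref{eq:theta}, the resulting scalar factor is $1+O(q^{k_0})$ times the one for $n_0$. This proves \eqref{eq:descend}.

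The main term on the right of \eqref{eq:descend} is a fixed bounded linear function of $\Pi_{n_0\pm1}\bW_n^{\pm\pm}$. By Lemma \ref{lem:telescope}, these elements sum over any interval in $(n_0,2K]$ to $O(1+K^2\eps)$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of the correction theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:correction}]
We first show how to halve the error. Let $\mu$ be a large integer, put $K=\mu^2$, and suppose that $N\mu^6\eps\le1$. Given a $2\eps$-solution $u$, apply Proposition \ref{prop:drift} to $W=-\mu E$. Let $v'$ be the noise of Lemma \ref{lem:transport} for $\psi=\omega_L+\frac12\psi_1$. Put
\[
s'=(1+z/4)\,s\,(1+z/4),\qquad v''=i(s'u-us'),\qquad v=v'+v''.
\]
Then $u^*v''+v''^*u=i[s',E]$, which has $\|\cdot\|_*$-norm $O(\eps)$. Covariance gives $\tau(yu_{ij})=0$ for $y\in\mc N^\delta$. Hence $\E(v''^*v'')$ equals a scalar plus $\frac12(z+V^*zV)$, up to $O(\eps+\|z\|^2)$.

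Put $r=\tilde\tau(\E(v^*v)+\mu E)$ and $\xi=u^*v+v^*u$. Lemma \ref{lem:transport} and Proposition \ref{prop:drift} give $|r|\le C$ and
\begin{equation}\label{eq:onestep}
\|\E(v^*v)-r+\mu E\|\le C(\varrho\mu+1)\eps,\qquad\|\xi\|_*\le C\eps\log\mu .
\end{equation}

Let $dv$ denote $v$ with $S,s$ replaced by $dS_t,ds_t$. Starting from an $\eps$-solution, with time shifted to begin at $0$, consider the equation
\[
du_t=dv(u_t)-\tfrac12r(u_t)\,u_t\,dt .
\]
For fixed $K$ and $L$, the noise is a finite sum of terms $a(u)\,dS\,b(u)$, where $a,b$ are norm-Lipschitz on the set $\|u^*u-1\|<3\eps$. By the operator norm inequality for free stochastic integrals \cite[Theorem 3.2.1]{BS}, Picard iteration gives a norm-continuous solution as long as $\|E_t\|\le2\eps$. The iterates have self-adjoint entries and transform correctly under $\delta$ and $\beta$, so the same holds for $u_t$.

By It\^o's formula \cite{BS} and \eqref{eq:onestep},
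\[
dE_t=d\xi_t-\mu E_t\,dt+O\big((\varrho\mu+1)\eps\big)\,dt .
\]
Put $X_t=\int_0^te^{\mu t'}d\xi_{t'}$. This is a self-adjoint element of the algebra $\mc A$ at time $t$. For $t\le2/\mu$ its integrand has $\|\cdot\|_*$-norm at most $\varsigma=C\eps\log\mu$. It\^o's formula and the definition of $\|\cdot\|_*$ give
\[
\frac d{dt}\tilde\tau(X_t^{2m})\le m\varsigma^2\sum_{a+b=2m-2}\tilde\tau(|X_t|^a)\,\tilde\tau(|X_t|^b).
\]
By the Cauchy--Schwarz inequality, the terms with $a,b$ odd sum to at most those with $a,b$ even. As in \cite{BS}, the even moments of $X_t$ are then bounded by those of a semicircular element of variance $2\varsigma^2t$. So $\|X_t\|\le C\varsigma\sqrt t$, and
\[
\|E_t\|\le\big(e^{-\mu t}+C\varrho+C\mu^{-1/2}\log\mu\big)\eps\qquad(t\le2/\mu).
\]
If $N$ and $\mu$ exceed absolute constants, the right side is at most $(e^{-\mu t}+\frac14)\eps$. The solution therefore exists up to time $2/\mu$, and it is then an $(\eps/2)$-solution.

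Now repeat this with $\mu_m=\mu_0m^2$ and $\eps_m=2^{1-m}c_0/N$, for $m=1,2,\dots$. Here $\mu_0$ is a large absolute constant, and $c_0$ is chosen so that $N\mu_m^6\eps_m\le1$ for all $m$. The total time is at most $4/\mu_0$. The process $\exp(\frac12\int_0^tr)\,u_t$ is a bounded martingale, so $u_t$ converges in $L_2$ to a covariant matrix $u_\infty$ with self-adjoint entries. It is unitary because $\eps_m\to0$. Its conditional expectation onto $\mc M_0$ is $\exp(-\frac12\int r)\,u_0$, and this factor is at least $1/2$ when $\mu_0$ is large.
\end{proof}

\section{Applications: entropy and non-isomorphism}\label{sec:app}

\begin{thm}\label{thm:entropy}
For $N\ge N_0$, we have $c\sqrt N\le h(L_\infty(O_N^+))<\infty$.
\end{thm}

The proof uses a copy of the Haar generators that is correlated with a circular matrix.

\begin{lem}\label{lem:corr}
There is a solution $u\in M_N(\mc M)$ whose entries have the same law as those of $w$, and for which $\rho:=\tilde\tau(S^{0*}w^*u)\ge cN^{-3/4}$.
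\end{lem}

\begin{proof}
Define $\mc T$ by \eqref{eq:T0} with $S=S^0$. For an integer $K\ge2$, put
\[
\psi=K^{-3/2}\kappa,\qquad v_0=w\,\mc T\psi,\qquad u_0=w+v_0+\bar v_0 .
\]
For equivariant $\psi'\in M_N(\mc C)$, the entries of $\mc T\psi'$ are linear combinations of free circular elements, and both of its variance matrices equal $\|\psi'\|^2$. The free Khintchine inequality gives $\|\mc T\psi'\|\le2\|\psi'\|$.

Since $w$ is an exact solution, $v_0^Tw=\mc T\Theta\psi$. By \eqref{eq:kappa}, $\|v_0\|$ and $\|\bar v_0\|$ are $O(K^{-1})$, and
\[
\|u_0^*u_0-1\|\le2\|\mc T(1+\Theta)\psi\|+\|v_0+\bar v_0\|^2\le CK^{-2}.
\]
So $u_0$ is a $(c_0/N)$-solution for some $K\le C\sqrt N$. Also $S^0=\mc T\mathsf e$, so \eqref{eq:kappa} gives $\tilde\tau(S^{0*}w^*u_0)=K^{-3/2}$.

Let $u=u_\infty$ be given by Theorem \ref{thm:correction}. Then $\rho\ge\frac12K^{-3/2}$. For $n\ge1$, covariance gives $\tau(u^{(n)})=\tau(w^{(n)})\,\tau(u^{(n)})=0$. So the entries of $u$ have the Haar law.
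\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Finiteness is \cite{BV}. Let $u$ and $\rho$ be as in Lemma \ref{lem:corr}. Fix a neighbourhood $\mc O$ of the law of $w$, small enough that $\|U\|_2\le2$ on $\Gamma_d(\mc O)$.

The algebra $\mc M$ is generated by $w$, $S^0$ and countably many further free semicircular elements. Model $w$ by deterministic matrices, which is possible by \cite{BCV}. Model $S^0$ by an $Nd\times Nd$ complex Ginibre matrix $S_d$, and the other generators by independent GUE matrices. These models are asymptotically free \cite{Voi}. Approximate the entries of $u$ in $L_2$ by self-adjoint polynomials in the generators, and truncate by functional calculus. We obtain deterministic contractions $w_d\in M_{Nd}(\C)$ with the following property. With probability tending to $1$, we have $\|S_d\|_2\le2$ and there is $U\in\Gamma_d(\mc O)$ with
\[
Z(U):=\operatorname{Re}\tr(S_d^*w_d^*U)\ge\rho/2 .
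\]

Cover $\Gamma_d(\mc O)$ by the $(\rho/16)$-neighbourhoods of $n_{\rho/16}(\mc O,d)$ orbits. The group $U(d)$ has a $(\rho/64)$-net in operator norm of size at most $(C/\rho)^{d^2}$. So $\Gamma_d(\mc O)$ has a deterministic $(\rho/8)$-net of size at most $n_{\rho/16}(\mc O,d)\,(C/\rho)^{d^2}$. With probability tending to $1$, some point $U'$ of this net has $Z(U')\ge\rho/4$.

For each fixed $U'$, the variable $Z(U')$ is a centred Gaussian of variance at most $4/(Nd)^2$. It exceeds $\rho/4$ with probability at most $\exp(-\rho^2N^2d^2/128)$. The union bound therefore gives
\[
\limsup_d\ d^{-2}\log n_{\rho/16}(\mc O,d)\ge\frac{\rho^2N^2}{128}-\log\frac C\rho .
\]
The right side does not depend on $\mc O$, and it is at least $c\sqrt N$ for large $N$.
\end{proof}

\begin{cor}\label{cor:noniso}
Let $N\ge3$.
\begin{enumerate}
\item For all sufficiently large $N'$, we have $L_\infty(O_N^+)\not\cong L_\infty(O_{N'}^+)$.
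\item For the same $N'$ and all $p,p'\in[2,\infty)$, we have $C^*_p(\F O_N)\not\cong C^*_{p'}(\F O_{N'})$. In particular, $C(O_N^+)\not\cong C(O_{N'}^+)$.
\item If $N\ge N_0$, the fundamental group of $L_\infty(O_N^+)$ is trivial.
\end{enumerate}
\end{cor}

\begin{proof}
(1) An isomorphism of II$_1$ factors preserves the trace, and hence $h$. So it is enough that $N'\ge N_0$ and $c\sqrt{N'}>h(L_\infty(O_N^+))$.

(2) By \cite[Theorem 1.1]{BR}, the Haar state is the only tracial state on each of the two algebras. An isomorphism would preserve it, and would extend to the von Neumann algebras of the GNS representations. This contradicts (1).

(3) For a II$_1$ factor $M$ and $0<t<1$, one has $h(M)\le t^2h(M^t)$ \cite{HJK}. The reason is that a $d\times d$ model of $M$ is determined, up to conjugacy, by its corner of size about $td$. If $M^t\cong M$, this contradicts $0<h(M)<\infty$.
\end{proof}

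\begin{rem}
The exponent $1/2$ in Theorem \ref{thm:entropy} comes from the factor $N$ in \eqref{eq:loss} and Lemma \ref{lem:transport}, which restricts Theorem \ref{thm:correction} to errors of size $c_0/N$. We do not expect it to be optimal. Distinguishing all values of $N$ by this method would require showing that $N\mapsto h(L_\infty(O_N^+))$ is injective, which we have not done.
\end{rem}

\end{document}
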